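\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Le}{Lemma}
\newtheorem{Co}{Corollary}
\newtheorem{Df}{Definition}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\a{\alpha}
\def\d{\delta}
\def\g{\gamma}
\def\l{\lambda}
\def\r{\rho}
\def\p{\varphi}
\def\k{\kappa}
\def\om{\omega}
\def\L{\Lambda}
\def\ra{\rightarrow}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE {\bf Linear groups without a finite basis of laws.}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{ABSTRACT}

We give a negative answer to the finite basis problem for linear groups and for
polycyclic groups. Our example is a group of $4\times4$ matrices over the
Gaussian integers, with a nilpotent subgroup of class 2 and index 32, whose laws
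have no finite basis. We also construct a solvable linear group with this
property over every infinite field of positive characteristic.

\section{Introduction.}

Lyndon \cite{Ly} proved that the laws of a nilpotent group follow from finitely
many of them. Oates and Powell \cite{OP} proved the same for finite groups, and
Cohen \cite{Co} for metabelian groups. Groups without a finite basis of laws
were found in 1970 by Olshanskii \cite{Ol}, Adian \cite{Ad} and Vaughan-Lee
\cite{VL}. It is an old question whether a linear group, or a polycyclic group,
can be among them; see the surveys \cite{BO}, \cite{GK} for the background.

By Platonov's theorem \cite{Pl}, a linear group with a nontrivial law has a
subgroup of finite index whose commutator subgroup is nilpotent. Krasil'nikov
\cite{Kr} proved that every group with nilpotent commutator subgroup is finitely
based. This covers all supersolvable groups and all Zariski connected linear
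groups. Thus only the passage to a finite extension was in doubt. To my
knowledge it was unsettled even for finitely generated virtually nilpotent
groups.

We show that this passage can destroy the finite basis. Let $\iota=\sqrt{-1}$,
and let $S$ be the group of order 16 generated by the matrices
\[
\iota\cdot1,\qquad
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Let $G\subset GL_4(\Z[\iota])$ consist of the block matrices
\begin{equation}\label{G}
\begin{pmatrix}d&a&z\\0&s&b\\0&0&1\end{pmatrix},\qquad d=\pm1,\quad s\in S,
\end{equation}
where the row $a$, the column $b$ and the scalar $z$ are arbitrary over
$\Z[\iota]$. The matrices with $d=1$, $s=1$ form a finitely generated
torsion-free normal subgroup $H$ of class 2 and index 32. So $G$ is polycyclic.

\begin{Th}\label{main}
(i) The group $G$ has no finite basis of laws.

(ii) Over a field $K$ there exists a linear group without a finite basis of
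laws if and only if $K$ is infinite.
\end{Th}
Theorems \ref{zero} and \ref{pos} contain more precise statements. In
particular, the laws of our groups do not follow from their laws in any bounded
number of variables.

The method resembles that of Grishkov's paper on Lie algebras with triality
\cite{Gr}. He fixes a finite group and a sum $\L$ of its irreducible modules.
An algebra on which the group acts with constituents from $\L$ is then replaced
by a graded algebra of coordinates. Identities are translated by substituting
generic elements and comparing coefficients, and algebras are rebuilt from
coordinates by contraction with $\L$. The complex Lie algebra of $H$ is an
algebra of this kind for the group $S$, since its constituents are two
two-dimensional modules and a trivial one. Our proof has two similar steps. We
attach to each law its coordinates in a graded group ring, and we build finite
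test groups from coordinate rings of characteristic 2.

Some ingredients are borrowed. Laws involving a conjugate by a long
product of commutators, and the use of a small wreath product to evaluate them,
go back to Vaughan-Lee \cite{VL}. Our laws in characteristic $p$ are in the
spirit of Drensky's examples for Lie algebras \cite{Dr}. The coordinates are
Fox derivatives \cite{Fo}, obtained from matrices as in Magnus \cite{Ma}. The
new point is to make such laws survive inside the variety of a linear group.

In the third section we set up the coordinates. In the fourth section we treat
the group $G$; the test groups come from a Gauss sum whose parity detects
nondegenerate alternating forms. In the fifth section we apply the same method
in positive characteristic. The proofs are self-contained.

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, and longer commutators are
left-normed. The letter $F$ denotes a free group of finite rank. On any group
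ring, $*$ is the linear map with $g^*=g^{-1}$. Homomorphisms of groups are
extended to group rings without change of notation.

\section{Coordinates of a law}

\begin{Df}
A sequence $w_1,w_2,\ldots$ of laws of a group $\Gamma$ is {\bf separated} if
for every $k$ there are a group $B$, a subgroup $N\subset B$ and an index $n$
such that

1) every value in $B$ of a law of $\Gamma$ in $k$ variables lies in $N$;

2) some value of $w_n$ in $B$ does not lie in $N$.
\end{Df}

\begin{Le}\label{sep}
Let $w_1,w_2,\ldots$ be a separated sequence of laws of $\Gamma$. Suppose that
a group $\widetilde\Gamma$ maps onto $\Gamma$ and satisfies all $w_n$. Then for
no $k$ do the laws of $\widetilde\Gamma$ follow from its laws in $k$ variables.
In particular $\widetilde\Gamma$ is not finitely based.
\end{Le}
\pf The values in $B$ of the $k$-variable laws of $\widetilde\Gamma$ generate a
normal subgroup $N_0\subseteq N$. The group $B/N_0$ satisfies these laws and
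does not satisfy $w_n$. \qed

\begin{Df}
Let $\pi:X\ra Y$ be a surjective homomorphism of groups, and let $E$ be a finite
abelian group, written additively. We denote by $X^\sharp$ the group of pairs
$(\k,e)$, where $e\in E$ and $\k:E\ra X$ is a function with $\pi\k$ constant.
The product is
\[
(\k,e)(\k',e')=\bigl(x\mapsto\k(x)\k'(x+e),\ e+e'\bigr).
\]
For a subgroup $F_1\subseteq F$, a homomorphism $\theta:F_1\ra X$ is
{\bf admissible} if $\pi\theta$ extends to a homomorphism $F\ra Y$.
\end{Df}
Thus $X^\sharp$ is a subgroup of the wreath product $X\wr E$. The next Lemma is
a version of the Kaloujnine--Krasner embedding.

\begin{Le}\label{adm}
Let $w\in F$ be a law of $X^\sharp$, and let $F_1$ be the kernel of a
homomorphism $\psi:F\ra E$. Then $w\in F_1$, and $\theta(w)=1$ for every
admissible $\theta:F_1\ra X$.
\end{Le}
\pf Since $X^\sharp$ maps onto $E$, we have $w\in F_1$. Since $F$ is free, there
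is a homomorphism $\r:F\ra X$ with $\pi\r=\pi\theta$ on $F_1$. For
$x\in\psi(F)$ choose $\tau_x\in\psi^{-1}(x)$, with $\tau_0=1$, and put
\[
\k_f(x)=\r(\tau_x)^{-1}\,\theta\bigl(\tau_xf\tau_{x+\psi(f)}^{-1}\bigr)\,
\r(\tau_{x+\psi(f)}).
\]
For $x\notin\psi(F)$ put $\k_f(x)=\r(f)$. Then $\pi\k_f(x)=\pi\r(f)$ and
$\k_f(x)\k_{f'}(x+\psi(f))=\k_{ff'}(x)$. So $f\mapsto(\k_f,\psi(f))$ is a
homomorphism $F\ra X^\sharp$, and $\theta(w)=\k_w(0)=1$. \qed

The following Lemma plays the part of Proposition 1 of \cite{Gr}.

\begin{Le}\label{coord}
Let $F_1$ be free with basis $f_1,\ldots,f_r$, and let $w\in F_1$ have exponent
sums $e_1,\ldots,e_r$. There are elements $\a_j,\d_{ij}\in\Z F_1$, the
{\rm coordinates} of $w$, with the following properties.

(i) Let $R$ be a ring, $\p:F_1\ra GL_m(R)$ a homomorphism, $a_j$ rows and $b_j$
columns of length $m$, and $z_j\in R$. Then the homomorphism
\[
f_j\mapsto\begin{pmatrix}1&a_j&z_j\\0&\p(f_j)&\p(f_j)b_j\\0&0&1\end{pmatrix}
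\]
sends $w$ to
\[
\begin{pmatrix}1&\sum a_j\p(\a_j)&\sum e_jz_j+\sum a_i\p(\d_{ij})b_j\\
0&\p(w)&\p(w)\sum\p(\a_j^*)b_j\\0&0&1\end{pmatrix}.
\]

(ii) If all $e_j=0$, then $\d_{ij}+\d_{ji}^*=\a_i\a_j^*$ for all $i,j$.
\end{Le}
\pf Consider triples $(f,\a,\d)$, where $f\in F_1$, $\a$ is a column of length
$r$ over $\Z F_1$ and $\d$ is an $r\times r$ matrix over $\Z F_1$. On matrices
let $*$ include transposition. The triples form a group under
\[
(f,\a,\d)(f',\a',\d')=(ff',\ \a f'+\a',\ \d+\d'+\a f'\a'^*).
\]
Send $f_j$ to $(f_j,\varepsilon_j,0)$, where $\varepsilon_j$ is the $j$-th unit
column, and let $(w,\a,\d)$ be the image of $w$. By this product rule the last
matrix in (i) depends multiplicatively on $w$. It has the required value for
$w=f_j$, which proves (i).

The same rule shows that $\d+\d^*-\a\a^*$ depends additively on $w$. For
$w=f_j$ it equals $-\varepsilon_j\varepsilon_j^*$. Hence it is the diagonal
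matrix with entries $-e_j$, and (ii) follows. \qed

\section{A virtually nilpotent group.}

In this section $E=(\Z/2)^2$. Put
\begin{equation}\label{wn}
w_n=[u,u^{h_n}],\qquad u=[y_1,y_2,y_3],\qquad
h_n=x_0^2\,[x_1,x_2]\cdots[x_{2n-1},x_{2n}].
\end{equation}
The group $S$ has exponent 4, and its squares and commutators are $\pm1$. Hence
in $G$ every value of $u$ lies in $H$, and every value of $h_n$ has $d=1$,
$s=\pm1$. Such an element conjugates $u$ to $u^{\pm1}$ modulo the centre of $H$.
Therefore {\it all $w_n$ are laws of $G$}.

Let $G_\C$ be the group of matrices (\ref{G}) with complex $a,b,z$. For fixed
diagonal blocks, the entries of the value of a word are polynomials in the other
entries. So $G$ and $G_\C$ have the same laws. Let $G_0\subset G_\C$ be given by
$d=1$. We form $G_0^\sharp$ using the projection $G_0\ra S$.

\begin{Le}\label{four}
Every law of $G$ is a law of $G_0^\sharp$.
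\end{Le}
\pf Let $\chi,\eta$ run over the characters $E\ra\{\pm1\}$. Consider the
families of complex matrices
\[
\begin{pmatrix}\chi(e)&a_\chi&z_{\chi\eta}\\0&s&b_\eta\\0&0&\eta(e)\end{pmatrix},
\qquad e\in E,\quad s\in S,
\]
indexed by the pairs $(\chi,\eta)$. They form a subgroup of a direct power of
$\{\pm1\}\times G_\C$, so they satisfy the laws of $G$. Send such a family to
$(\k,e)$, where $\k(x)\in G_0$ has middle block $s$ and
\[
a=\sum_\chi\chi(x)a_\chi,\qquad b=\sum_\eta\eta(x+e)b_\eta,\qquad
z=\sum_{\chi,\eta}\chi(x)\eta(x+e)z_{\chi\eta}.
\]
Multiplying the matrices shows that this is a homomorphism to $G_0^\sharp$. It
is surjective because the characters span the functions on $E$. \qed

For a group $\Gamma$ let $I(\Gamma)\subset\Z\Gamma$ be the ideal of elements
sent to the zero matrix by all homomorphisms $\Gamma\ra S$. A homomorphism
$F\ra S$ may be multiplied by any character $F\ra\langle\iota\rangle$. Hence
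\begin{equation}\label{grad}
\mbox{\it the ideal $I(F)$ is homogeneous for the grading of $\Z F$ by
$F/F'F^4$.}
\end{equation}

We now construct the coordinate ring of a test group. Fix $n$. Let $Q$ be the
relatively free group on $q_1,\ldots,q_{2n}$ defined by the laws
$x^4=[x,y]^2=[x,y,z]=1$, and let $V=Q/Q^2Q'\simeq\F_2^{2n}$. Then
$Q/Q'\simeq(\Z/4)^{2n}$, and the commutator induces a surjection
$\L^2V\ra Q'$. The homomorphisms $Q\ra S$ are
\begin{equation}\label{homs}
q_j\mapsto\zeta_j\,\sigma_1^{\mu(q_j)}\sigma_2^{\nu(q_j)},\qquad
\zeta_j\in\langle\iota\rangle,\quad\mu,\nu\in V^*.
\end{equation}
View $\om\in\L^2V$ as an alternating form on $V^*$. Then (\ref{homs}) sends
$\om$ to $(-1)^{\om(\mu,\nu)}$. So we may identify $Q'=\L^2V$, and the
homomorphisms to $S$ separate the elements of $Q'$. We also note that
\begin{equation}\label{sq}
q\in Q,\ q^2\in Q'\quad\Longrightarrow\quad q^2=1,
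\end{equation}
since such a $q$ is a square times an element of $Q'$.

Put $\l(q)=1\in\F_2$ if $q$ is a nondegenerate form in $Q'$, and $\l(q)=0$ for
all other $q\in Q$. Extend $\l$ additively to $\Z Q$ and $\F_2Q$.

\begin{Le}\label{gauss}
$\l(I(Q))=0$.
\end{Le}
\pf Average the image of $q$ over all homomorphisms (\ref{homs}). If
$q\notin Q'$, the average over the $\zeta_j$ is already zero. If $q=\om\in Q'$,
the average of $(-1)^{\om(\mu,\nu)}$ is the probability that $\mu$ lies in the
radical of $\om$, which is $2^{-{\rm rank}\,\om}$. Thus for
$\sum c_qq\in I(Q)$ we have
\[
\sum_{\om\in Q'}c_\om\,2^{\,2n-{\rm rank}\,\om}=0.
\]
Reduction modulo 2 gives the claim. \qed

Let $P=\langle t\rangle\times Q$, where $t$ has order 8, and let $A=\F_2P$.
Define a linear map $\ell:A\ra\F_2$ by
\[
\ell(t^2q)=\l(q),\qquad\ell(t^jq)=0\quad\mbox{for }j\not\equiv2\pmod 8.
\]
Both $\l$ and $\ell$ are supported on central elements, so they are invariant
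under conjugation. Also $\l(q^{-1})=\l(q)$. Hence
$J_0=\{r\in\F_2Q\mid\l(rQ)=0\}$ is a two-sided ideal stable under $*$, and so is
\[
J=(t^4+1)A+J_0A.
\]

\begin{Le}\label{ideal}
(i) $\ell(J^2)=0$.

(ii) $\ell(r^*)=\ell(r)$ for $r\in J$.

(iii) Every homomorphism $\p:F\ra P$ maps $I(F)$ into $J$.
\end{Le}
\pf We have $\ell(J_0A)=0$ and $(t^4+1)^2=0$, which gives (i). It is enough to
check (ii) for $r=(t^4+1)t^jq$. Then both sides equal $\l(q)$ if
$j\equiv2\pmod4$, and both vanish otherwise.

For (iii), write the image of $r\in I(F)$ in $\Z[P/\langle t^4\rangle]$ as
$\sum_{j=0}^3t^jr_j$ with $r_j\in\Z Q$. Any $\r:Q\ra S$ extends to
$P/\langle t^4\rangle$ by $t\mapsto\zeta$, for every
$\zeta\in\langle\iota\rangle$. So $\sum\zeta^j\r(r_j)=0$ for all such $\zeta$,
whence $r_j\in I(Q)$. By Lemma \ref{gauss} the reduction of $r_j$ modulo 2 lies
in $J_0$. \qed

Let $X$ be the finite group of matrices
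\[
m(g,a,z)=\begin{pmatrix}1&a&z\\0&g&ga^*\\0&0&1\end{pmatrix},\qquad
g\in P,\quad a,z\in A,
\]
with its projection onto $P$. Since
$m(1,a,z)\,m(1,a',z')=m(1,a+a',z+z'+aa'^*)$, Lemma \ref{ideal}(i) shows that
\[
N=\{m(1,a,z)\mid a\in J,\ \ell(z)=0\}
\]
is a subgroup of $X$.

\begin{Prop}\label{key}
Let $F$ have rank $k<2n$, and let $F_1\subseteq F$ be a finitely generated
subgroup. Suppose that $w\in F_1$ is killed by all admissible homomorphisms
$F_1\ra G_0$. Then every admissible homomorphism $\theta:F_1\ra X$ maps $w$
into $N$.
\end{Prop}
\pf Choose a basis $f_j$ of $F_1$. Apply Lemma \ref{coord}(i) to an arbitrary
homomorphism $F\ra S$ and arbitrary complex $a_j,b_j,z_j$. We obtain
\[
e_j=0,\qquad w-1,\ \a_j,\ \d_{ij}\in I(F).
\]
Write $\theta(f_j)=m(\p(f_j),a_j,z_j)$, where $\p:F\ra P$ is a homomorphism. A
bar will denote the image under $\p$ in $A$. Since $w\in F'$, the element
$\p(w)$ lies in $Q'$. It is killed by all homomorphisms $Q\ra S$, so $\p(w)=1$.
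Therefore
\[
\theta(w)=m\Bigl(1,\ \sum a_j\bar\a_j,\ \sum a_i\bar\d_{ij}a_j^*\Bigr),
\]
and $\bar\a_j,\bar\d_{ij}\in J$ by Lemma \ref{ideal}(iii). It remains to show
that $\ell$ kills the last entry.

By Lemmas \ref{coord}(ii) and \ref{ideal}, for all $a,b\in A$ we have
\begin{equation}\label{pair}
\ell(a\bar\d_{ij}b^*)+\ell(b\bar\d_{ji}a^*)
=\ell\bigl(a(\bar\d_{ij}+\bar\d_{ji}^*)b^*\bigr)
=\ell(a\bar\a_i\bar\a_j^*b^*)=0.
\end{equation}
Thus the terms with $i\ne j$ cancel in pairs. Taking $i=j$ in (\ref{pair}) shows
that $a\mapsto\ell(a\bar\d_{jj}a^*)$ is additive. Its value at each $a\in P$ is
$\ell(\bar\d_{jj})$. So it suffices to prove $\ell(\bar\d)=0$ for $\d=\d_{jj}$.

Put $\a=\a_j$, and decompose $\d$ and $\a$ into components $\d_v$, $\a_v$, where
$v\in F/F'F^4\simeq(\Z/4)^k$. By (\ref{grad}) all components lie in $I(F)$. The
component of degree $v$ of the equality $\d+\d^*=\a\a^*$ is
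\[
\d_v+(\d_{-v})^*=\sum_{v'}\a_{v+v'}(\a_{v'})^*.
\]
The right side maps into $J^2$, so $\ell(\bar\d_v)=\ell(\bar\d_{-v})$ by Lemma
\ref{ideal}. Hence the components with $v\ne-v$ also cancel in pairs.

If $v=-v$, then $\d_v$ is a combination of elements $f=y^2c$ with $y\in F$,
$c\in F'$. Let $\p_Q$ be the $Q$-component of $\p$. If $\p_Q(f)\notin Q'$, then
$\ell(\bar f)=0$. Otherwise $\p_Q(y)^2\in Q'$, and (\ref{sq}) gives
$\p_Q(f)=\p_Q(c)$. This element lies in $\L^2V_0$, where $V_0$ is the image of
$F$ in $V$. Its rank is at most $\dim V_0\le k<2n$. So it is degenerate, and
again $\ell(\bar f)=0$. \qed

\begin{Th}\label{zero}
The laws (\ref{wn}) of $G$ form a separated sequence. Hence for no $k$ do the
laws of $G$ follow from its laws in $k$ variables.
\end{Th}
\pf Given $k$, choose $n$ with $2n>k$. Put $B=X^\sharp$, and let $N^E\subset B$
be the subgroup of pairs $(\k,0)$ with $\k(E)\subseteq N$.

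Let $w\in F$ be a law of $G$, where $F$ has rank $k$, and let
$f\mapsto(\k_f,\psi(f))$ be a homomorphism $F\ra B$. By Lemmas \ref{four} and
\ref{adm}, $w$ lies in $F_1=\ker\psi$ and satisfies the hypothesis of
Proposition \ref{key}. For each $x\in E$ the map $f\mapsto\k_f(x)$ is a
homomorphism $F_1\ra X$. It is admissible, because the common $P$-component of
the $\k_f(x)$ is a homomorphism on all of $F$. So $\k_w(x)\in N$, and the value
of $w$ lies in $N^E$.

Now we evaluate $w_n$. Let $y_1=(\k,0)$, where $\k(0)=m(1,1,0)$ and $\k(x)=1$
for $x\neq0$. Let $y_2=(1,e)$ and $y_3=(1,e')$, where $e,e'$ generate $E$.
Conjugates of $y_1$ with different supports commute, so
\[
u=y_1\,(y_1^{y_2})^{-1}(y_1^{y_3})^{-1}y_1^{y_2y_3}.
\]
This is a pair $(\k',0)$ with $\k'(0)=m(1,1,0)$. For $x_0,x_1,\ldots,x_{2n}$
take the constant functions with values
$m(t,0,0),m(q_1,0,0),\ldots,m(q_{2n},0,0)$. Then $h_n$ is the constant function
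$m(h,0,0)$, where $h=t^2\om$ and $\om=[q_1,q_2]\cdots[q_{2n-1},q_{2n}]$ is
nondegenerate. The coordinate of $w_n$ at $0\in E$ is
\[
[m(1,1,0),\,m(1,h,0)]=m(1,0,h+h^{-1}).
\]
As $\ell(h+h^{-1})=\ell(t^2\om)+\ell(t^6\om)=1$, this value is not in $N^E$.
The last assertion follows from Lemma \ref{sep}. \qed

\begin{Co}\label{cor}
Each of the following classes contains a group without a finite basis of laws:

(i) polycyclic subgroups of $GL_8(\Z)$;

(ii) complex linear algebraic groups whose identity component is unipotent of
dimension 5;

(iii) finitely generated torsion-free groups with a subgroup of finite index
that is nilpotent of class 2.
\end{Co}
\pf For (i) embed $\Z[\iota]$ in $M_2(\Z)$ and take $G$. For (ii) take $G_\C$.

For (iii), write $G/H=F/R$. It is well known that $F/R'$ is torsion-free.
Indeed, if $f^m\in R'$ with $m>0$, then $f$ has finite order in the
abelianization of the free group $\langle f\rangle R$. So $f$ lies in its
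commutator subgroup, which is contained in $R$. As $R/R'$ is torsion-free,
$f\in R'$.

Let $\widetilde G$ be the fibre product of $G$ and $F/R'$ over $G/H$. It
contains $H\times R/R'$ with finite index. An element of finite order has
trivial image in $F/R'$, so it lies in $H$ and is trivial. The group $F/R'$
satisfies all $w_n$, because the values of $u$ lie in its abelian normal
subgroup $R/R'$. Now Lemma \ref{sep} applies to $\widetilde G$. \qed

{\bf Note.} The matrices (\ref{G}) with $s$ diagonal form a triangular subgroup
of index 2 in $G$. Its commutator subgroup is nilpotent, so it is finitely based
by \cite{Kr}. Thus Krasil'nikov's theorem fails already for extensions of
index 2.

\section{Application of the method in positive characteristic}

In this section $K$ is an infinite field of characteristic $p>0$, and $E=\F_p$.

Let $R=R_0\oplus\cdots\oplus R_p$ be a commutative graded $\F_p$-algebra, and let
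$R_+=R_1\oplus\cdots\oplus R_p$. We consider groups of affine maps of $R$ of the
form
\begin{equation}\label{aff}
b\mapsto d\,(1+y)\,t(b)+v,\qquad d\in R_0^\times,\quad y\in R_+,\quad v\in R,
\end{equation}
where $t$ runs over an abelian group of graded $R_0$-automorphisms of $R$. The
map determines $d,y,t,v$, and both $d$ and $t$ depend on it multiplicatively.
We denote homogeneous components by $y^{(e)}$, $v^{(e)}$. We call $t$
{\it scalar} if for some $\chi\in R_0^\times$ it acts on each $R_e$ as $\chi^e$.
We call the map {\it unipotent} if $d=1$ and $t=1$.

Let $g,g'$ be unipotent, with parameters $(y,v)$ and $(y',v')$. Then $[g',g]$ is
the translation by $(y'v-yv')(1+y)^{-1}(1+y')^{-1}$. Hence the commutator
$[g',g,\ldots,g]$, with $p$ entries $g$, is the translation by
\begin{equation}\label{engel}
\pm\,(y^{(1)})^{p-1}\bigl(y'^{(1)}v^{(0)}-y^{(1)}v'^{(0)}\bigr).
\end{equation}

First take $R=K[\xi_1,\ldots,\xi_p]/(\xi_1^2,\ldots,\xi_p^2)$. Let
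$T=(K^\times)^p$ act by scaling the $\xi_i$, and let $Z\subset T$ be the
subgroup of scalars. Let $X_K$ be the group of all maps (\ref{aff}) with
$t\in T$. Using the projection $X_K\ra T/Z$, we put
\[
G_K=X_K^\sharp .
\]
This group is solvable. It lies in $X_K\wr E$, and so in $GL_{p(2^p+1)}(K)$. Put
\begin{equation}\label{wp}
w_n=[u^{c_n},\underbrace{u,\ldots,u}_{p}],\qquad u=[z_1^p,z_2^p],\qquad
c_n=[x_1,x_2]\cdots[x_{2n-1},x_{2n}].
\end{equation}
In $G_K$ the values of $u$ and $c_n$ have the form $(\k,0)$. For $u$ all $\k(x)$
are unipotent. For $c_n$ all $\k(x)$ have scalar $t$, since $G_K$ maps to the
abelian group $T/Z$. So in each coordinate we may apply (\ref{engel}) with
$y'^{(1)}$ a scalar multiple of $y^{(1)}$. Since $(y^{(1)})^p=0$ in $R$,
{\it all $w_n$ are laws of $G_K$}.

Next we introduce coordinates. Let $F_1$ be the kernel of a homomorphism
$F\ra E$, with basis $f_1,\ldots,f_r$. The group $F_1/F'$ is free abelian, so we
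may fix a decomposition
\[
F_1/F_1'={\cal C}\times{\cal D},\qquad{\cal C}=F'/F_1'.
\]
Here ${\cal D}$ embeds in $F/F'$. Consider, for any $R$ as above, a homomorphism
$\theta$ from $F_1$ to a group of maps (\ref{aff}). Let $y_j,v_j$ be the
parameters of $\theta(f_j)$. Assume that for $c\in{\cal C}$ the automorphism
$t(c)$ is scalar, with factor $\chi(c)$. This holds for every admissible
$\theta:F_1\ra X_K$.

The linear part of $\theta(f)$, $f\in F_1'$, is multiplication by a product of
factors $(1+t(g)y_j)^{\pm1}$ with $g\in F_1/F_1'$. The list of factors depends
only on $f$. Moreover $t(ch)y_j^{(e)}=\chi(c)^e\,t(h)y_j^{(e)}$ for
$c\in{\cal C}$, $h\in{\cal D}$. Introduce commuting variables $Y_{j,h,e}$ of
weight $e$, where $h\in{\cal D}$ and $1\le e\le p$. Expanding the products, we
attach to each $\beta\in\Z F_1'$ a polynomial $\Psi_\beta$ in these variables,
of weight at most $p$ and with coefficients in $\F_p{\cal C}$. It does not
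depend on $R$ or $\theta$. The linear action of $\beta$ on $R$ is multiplication
by the element $\Psi_\beta(\theta)$, obtained by the substitution
\[
c\mapsto\chi(c),\qquad Y_{j,h,e}\mapsto t(h)y_j^{(e)}.
\]

\begin{Le}\label{frob}
Suppose that $\Psi_\beta(\theta)=0$ for all admissible $\theta:F_1\ra X_K$. Then
$\Psi_\beta$ is an $\F_p{\cal C}$-linear combination of the powers
$Y_{j,h,1}^p$.
\end{Le}
\pf Take arbitrary homomorphisms $\chi:{\cal C}\ra K^\times$ and
$\tau=(\tau_1,\ldots,\tau_p):F/F'\ra T$, and put $t(ch)=\chi(c)\tau(h)$. Take
$y_j=\sum_Iy_{j,I}\,\xi_I$ with arbitrary $y_{j,I}\in K$, where
$\emptyset\neq I\subseteq\{1,\ldots,p\}$ and $\xi_I=\prod_{i\in I}\xi_i$. This
defines an admissible homomorphism.

Consider a monomial $M=Y_{j_1,h_1,e_1}\cdots Y_{j_s,h_s,e_s}$ of weight
$e\le p$. In its value, the coefficient of $\xi_1\cdots\xi_e$ is
\[
\sum\ \prod_{l=1}^s\Bigl(y_{j_l,I_l}\prod_{i\in I_l}\tau_i(h_l)\Bigr).
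\]
The sum is over the ordered partitions $(I_1,\ldots,I_s)$ of $\{1,\ldots,e\}$
with $|I_l|=e_l$. Each term is a Laurent monomial in the $y_{j,I}$ and in the
values of the $\tau_i$ on a basis of $F/F'$. The term determines the $I_l$,
$j_l$ and $h_l$ up to order, so it determines $M$. The number of times it occurs
is the product of the factorials of the exponents in $M$. This number is prime
to $p$ unless $M=Y_{j,h,1}^p$.

Since $K$ is infinite, the coefficient in $\Psi_\beta$ of any other $M$ is
killed by every $\chi$. As ${\cal C}$ is free abelian, this coefficient is
zero. \qed

We turn to the test groups. Fix $n$. Let $L$ be the field with $p^2$ elements,
let $C$ be an elementary abelian $p$-group with basis $\g_1,\ldots,\g_n$, and
put $A=LC$. The augmentation $A\ra L$ will be called {\it reduction}. The power
$a^p$ of an element $a\in A$ depends only on the reduction of $a$.

Take $R=A[\xi]/(\xi^{p+1})$. Let $X_A$ be the finite group of maps (\ref{aff})
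in which $t$ is scalar, with a factor $\chi\in A^\times$, and $d,v^{(0)}\in L$.
Reduction of coefficients is a homomorphism on $X_A$, and it does not change $d$
and $v^{(0)}$.

\begin{Prop}\label{keyp}
Let $w\in F$ be a law of $G_K$, let $F_1$ be the kernel of a homomorphism
$F\ra E$, and let $\theta:F_1\ra X_A$ be any homomorphism. Then $\theta(w)$ is
unipotent, with $y,v\in A\xi^p$. For fixed $w$ and $F_1$, the element $v$
depends only on the reduction of $\theta$ and on the restriction of $\chi$
to $F'$.
\end{Prop}
\pf By Lemma \ref{adm}, $w$ is killed by all admissible homomorphisms
$F_1\ra X_K$. In such a homomorphism the character $d:F_1\ra K^\times$ is
arbitrary, so $w\in F_1'$. Lemma \ref{frob}, applied to $\beta=w-1$, shows that
$\theta(w)$ is unipotent with $y\in A\xi^p$.

For any affine action, the translation part of $w$ is
$\sum_j(\partial w/\partial f_j)\,v_j$, where the Fox derivatives act through
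the linear parts. Choose a representative $\hat g\in F_1$ of each
$g\in F_1/F_1'$, and write $\partial w/\partial f_j=\sum_g\beta_{j,g}\,\hat g$
with $\beta_{j,g}\in\Z F_1'$. The translation part becomes
\begin{equation}\label{transl}
\sum_{j,g}\Psi_{\beta_{j,g}}\cdot d(g)\,(1+y_{\hat g})\,t(g)v_j,
\end{equation}
where $y_{\hat g}\in R_+$ and the values of the $\Psi_{\beta_{j,g}}$ do not
depend on $d$ or on the $v_j$.

In $X_K$ take one $v_j$ equal to 1 and the others equal to 0, and let $d$ vary.
The sum (\ref{transl}) always vanishes, so each of its terms does. Hence Lemma
\ref{frob} applies to every $\beta_{j,g}$.

Now evaluate in $X_A$. Each $\Psi_{\beta_{j,g}}(\theta)$ is a fixed linear
combination of elements $\chi(c)\,(\chi(h)y_i^{(1)})^p$ with $c\in{\cal C}$.
These lie in $A\xi^p$ and are determined by the data in the statement. So
(\ref{transl}) equals $\sum\Psi_{\beta_{j,g}}(\theta)\,d(g)v_j^{(0)}$, which is
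determined by the same data. \qed

\begin{Th}\label{pos}
The laws (\ref{wp}) of $G_K$ form a separated sequence. Hence for no $k$ do the
laws of $G_K$ follow from its laws in $k$ variables.
\end{Th}
\pf Given $k$, choose $n>k$ and let $V=\F_p^n$. Let $B$ consist of the pairs
$(\k,a)$, where $a\in V$ and $\k:V^*\times\F_p\ra X_A$ satisfies two conditions:

(a) the reduction of $\k(\mu,x)$ does not depend on $(\mu,x)$;

(b) the factor $\chi$ of $\k(\mu,x)$ has the form $\chi_\mu\g^x$, where
$\chi_\mu\in A^\times$, and $\g\in C$ does not depend on $\mu$.

\noindent These pairs form a finite group under
\[
(\k,a)(\k',a')=\bigl((\mu,x)\mapsto\k(\mu,x)\k'(\mu,x+\mu(a)),\ a+a'\bigr).
\]
If the two factors have parameters $\g,\g'$ in (b), then their commutator has
\begin{equation}\label{comm}
\chi=\g'^{\,\mu(a)}\,\g^{-\mu(a')}
\end{equation}
at the point $(\mu,x)$, for every $x$.

Let $N$ be the set of pairs $(\k,0)\in B$ such that every $\k(\mu,0)$ is
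unipotent with parameters $y_\mu,v_\mu\in A\xi^p$, and $\sum_\mu v_\mu=0$. The
parameters of such maps add under composition, so $N$ is a subgroup.

Let $w\in F$ be a law of $G_K$, where $F$ has rank $k$, and let
$f\mapsto(\k_f,\psi(f))$ be a homomorphism $F\ra B$. Since $G_K$ maps onto
$T/Z$, which has infinite exponent, $w\in F'$ and $\psi(w)=0$. For $\mu\in V^*$
the map $\theta_\mu(f)=\k_f(\mu,0)$ is a homomorphism $\ker(\mu\psi)\ra X_A$, to
which Proposition \ref{keyp} applies.

Suppose that $\mu\psi=\mu'\psi$. Then $\theta_\mu$ and $\theta_{\mu'}$ have the
same domain. They have the same reduction by (a). By (\ref{comm}) their factors
$\chi$ agree on commutators, and hence on $F'$. So $\theta_\mu(w)$ and
$\theta_{\mu'}(w)$ have the same parameter $v$. Every fibre of
$\mu\mapsto\mu\psi$ has $p^{\,n-\dim\psi(F)}$ elements, a multiple of $p$.
Therefore $\sum_\mu v_\mu=0$, and the value of $w$ lies in $N$.

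Now we evaluate $w_n$. Let $e_1,\ldots,e_n$ be a basis of $V$. Put
$x_{2j-1}=(1,e_j)$ and $x_{2j}=(\k_j,0)$, where $\k_j(\mu,x)$ is the
substitution $\xi\mapsto\g_j^x\xi$. By (\ref{comm}) the coordinate of $c_n$ at
$(\mu,x)$ is the substitution $\xi\mapsto\g_\mu\xi$, where
$\g_\mu=\prod_j\g_j^{\mu(e_j)}$. As $\mu$ runs over $V^*$, $\g_\mu$ runs once
over $C$.

Choose $\zeta\in L\setminus\{0,1\}$, and consider the elements
\[
g_1:b(\xi)\mapsto\zeta\,b(\zeta\xi),\qquad g_2:b\mapsto(1+\xi)b+1
\]
of $X_A$. For $z_1,z_2$ take the constant functions $g_1$ and $g_1^{g_2}$. Then
$u$ is a constant unipotent function with coefficients in $L$. On maps with
coefficients in $L$, each of the pairs $(d,v^{(0)})$ and $(\chi,y^{(1)}/\xi)$
defines a homomorphism to the affine group of the line $L$. Under both of them,
$z_1^p$ and $z_2^p$ become nontrivial homotheties with different centres, which
do not commute. So $u$ has $v^{(0)}=v_0$ and $y^{(1)}=y_0\xi$ with
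$v_0,y_0\in L^\times$.

At $(\mu,0)$ the conjugate $u^{c_n}$ has $v'^{(0)}=v_0$ and
$y'^{(1)}=\g_\mu^{-1}y_0\xi$. By (\ref{engel}) the coordinate of $w_n$ there is
the translation by $v_\mu=\pm v_0y_0^p(\g_\mu^{-1}-1)\xi^p$, with a sign
independent of $\mu$. Hence
\[
\sum_\mu v_\mu=\pm v_0y_0^p\Bigl(\sum_{\g\in C}\g\Bigr)\xi^p\neq0,
\]
and this value of $w_n$ is not in $N$. It remains to apply Lemma
\ref{sep}. \qed

\noindent{\bf Proof of Theorem \ref{main}.} Part (i) is contained in Theorem
\ref{zero}. For (ii), use Corollary \ref{cor}(i) if $K$ has characteristic 0,
and Theorem \ref{pos} if $K$ is infinite of positive characteristic. If $K$ is
finite, then every linear group over $K$ is finite, and so is finitely based by
\cite{OP}. \qed

{\bf Note.} All our separating laws are commutator relations in a nonabelian
nilpotent normal subgroup. The argument does not decide whether every virtually
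abelian group is finitely based.

\end{document}
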